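\documentclass{amsart}
\usepackage{amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\renewcommand{\d}{\mathrm{d}}

\begin{document}

\title[Brownian motion of a charge in the Maxwell field]{``Thermal domain of dependence'': return to equilibrium and Brownian motion of a charge in the Maxwell field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 82C05, 35Q61; Secondary 37A25, 60F17}
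\keywords{Huygens' principle, Maxwell--Lorentz equations, Brownian motion, Einstein relation, Kolmogorov flow}

\begin{abstract}
This article derives Brownian motion, Ohm's law and the Einstein relation from the deterministic Hamiltonian dynamics of one classical charge and the three-dimensional Maxwell field, with thermal initial data. The charge and the temperature are fixed and arbitrary. No weak-coupling limit, dipole approximation or thermostat is used. These results hold for a particle in a nondegenerate energy band with speeds below that of light. For the relativistic kinetic energy, that is, for the Abraham model, we prove return to equilibrium: the Gibbs state seen from the particle defines a Kolmogorov flow. The proofs adapt the ``bootstrap domain of dependence'' of Anderson and Bruno to a moving, nonlinear scatterer under permanent random illumination.
\end{abstract}

\maketitle

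\section{Introduction}

We study a rigid extended charge that interacts with the electromagnetic field in $\R^3$, when the field is initially in thermal equilibrium. Randomness enters only through the initial data. One expects the charge to forget its initial state and to diffuse. Under a small constant force it should acquire a steady drift, with mobility equal to the diffusion coefficient divided by the temperature. To prove such statements for a nonlinear, translation-invariant Hamiltonian system of a particle and a field, at fixed coupling, is a long-standing problem of non-equilibrium statistical mechanics.

We solve this problem for a band particle, whose kinetic energy is a periodic function of its momentum. For every temperature and every nonzero smooth, radial, compactly supported charge density, we prove exponential convergence to a steady state (Theorem~\ref{thm:exp}), an invariance principle with positive definite covariance (Corollary~\ref{cor:bm}), and Ohm's law with the Einstein relation (Corollary~\ref{cor:ohm}). For the Abraham model we prove return to equilibrium, again without smallness assumptions (Theorem~\ref{thm:K}). We do not prove the invariance principle for the Abraham model; see Remark~\ref{rem:limits}.

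The starting point is an idea from linear obstacle scattering. Anderson and Bruno~\cite{AB} deduce from Huygens' principle that, once the illumination has stopped, the boundary history over one traversal time of the obstacle determines the entire future. They call this time interval a bootstrap domain of dependence (DoD). We use the idea twice. First, all that a moving charge retains of its past is stored in the window of radiation that currently overlaps it. The radiation that arrives later is an independent white noise, so the deterministic dynamics acquires a Markov property. Second, the only obstruction to smoothing by this noise is a solution of the adjoint linearized equations that never leaves the window. The future of such a solution is fixed by its present, whatever the later illumination may be. But the illumination can bring the charge to one point with two different velocities, and the two resulting Doppler factors are incompatible.

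(The resolvent estimates of~\cite{AB} play no role here, since the present problem does not decouple in frequency. What we borrow is the finite window.)

\subsection{Overview}
Earlier work is reviewed in Section~\ref{sec:background}. Section~\ref{sec:prelim} introduces the equations and the Gibbs state. Section~\ref{sec:K} defines the DoD states and proves return to equilibrium. Section~\ref{sec:exp} makes this convergence uniform and exponential for band particles, and deduces the transport laws. Two technical arguments are placed in the appendices.

\subsection{Additional Background on Diffusion Theory}\label{sec:background}

The motion of a charged system in thermal radiation was studied by Einstein and Hopf~\cite{EH}. The mathematical theory of an extended charge and its own field is presented in~\cite{Spohn,KK}. It concerns fields of finite energy, and thus zero temperature; thermal states are expressly set aside in~\cite[\S1.1]{Spohn}. At finite energy a free charge approaches uniform motion, under the Wiener condition $\hat\rho\ne0$~\cite{KS,IKM} or for small charge~\cite{Germain}. For recent work on a rotating charge see~\cite{Kopylova}.

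At positive temperature, linear systems can be solved explicitly~\cite{FKM}. Jak\v{s}i\'c and Pillet~\cite{JP} proved return to equilibrium for confined nonlinear systems coupled to finitely many fixed linear functionals of a wave field, as in the dipole approximation. Theirs is the closest classical result. It also uses the Lax--Phillips theory to produce a Markov process. In our problem the coupling moves with the particle, and the particle is not confined.

Brownian motion has been obtained from gases of particles in the heavy-particle limit~\cite{DGL} and in the low-density limit~\cite{BGS}. At fixed parameters it is known for the periodic Lorentz gas~\cite{BS}, whose scatterers do not move. Ohm's law and the Einstein relation hold in that model after a Gaussian thermostat is added~\cite{CELS}. For a quantum lattice particle coupled to a thermal field, diffusion was proved by De Roeck and Fr\"ohlich~\cite{DF} and, in dimension three, by De Roeck and Kupiainen~\cite{DK}. Their particle has a periodic kinetic energy, like ours, but they assume weak coupling, large mass and an internal degree of freedom. The Einstein relation is proved in~\cite{DFS} for a quantum lattice particle at weak coupling, with an independent reservoir at each site. To our knowledge, neither diffusion nor the Einstein relation was previously known for a particle coupled nonlinearly and translation-invariantly to a field at arbitrary strength, and return to equilibrium was not known for the Abraham model.

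Several of our tools have precedents. Goldstein, Lebowitz and Ravishankar~\cite{GLR} studied a particle in an ideal gas through a Markov process in a finite window. The passage from controllability to total-variation bounds by a shift of the noise follows Shirikyan~\cite{Shirikyan}. The connectedness argument in Theorem~\ref{thm:K} is familiar from the theory of $T$-chains~\cite{MT}. The two corollaries use Gordin's martingale method and the Kawasaki formula; for the latter compare~\cite{CELS}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Maxwell--Lorentz equations}
Let $\rho\in C_c^\infty(\R^3)$ be real, radial and not identically zero, and let $R=\max\{|x|:x\in\operatorname{supp}\rho\}$. We set the speed of light equal to one. Given a constant external force $f\in\R^3$, the equations of motion are
\begin{equation}\label{eq:ML}
\begin{gathered}
\partial_tE=\nabla\times B-\rho(x-q)v,\qquad \partial_tB=-\nabla\times E,\\
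\nabla\cdot E=\rho(x-q),\qquad \nabla\cdot B=0,\\
\dot q=v=\nabla K(p),\qquad \dot p=f+\int\rho(x-q)(E+v\times B)\,\d x .
\end{gathered}
\end{equation}
Here $q\in\R^3$, and the momentum $p$ ranges over a space $\cM$.

\begin{defi}[Kinetic energies]\label{def:K}
The function $K$ is \emph{relativistic} if $\cM=\R^3$ and $K(p)=(m^2+|p|^2)^{1/2}$ with $m>0$. It is a \emph{band} if $\cM$ is the quotient of $\R^3$ by a lattice, $K\in C^\infty(\cM)$, $c_*:=\max|\nabla K|<1$, and the Hessian $K''$ is invertible on a dense subset of $\cM$. We always assume that $K$ is of one of these two types.
\end{defi}

The first type gives the Abraham model. An example of the second is the tight-binding energy $K(p)=-b\sum_i\cos p_i$ with $0<b<1/\sqrt3$.

\subsection{The translation representation}
For $\omega\in S^2$ let $P_\omega\eta=\eta-(\omega\cdot\eta)\omega$, and let
\[
H=\{F\in L^2(\R\times S^2;\R^3):\ \omega\cdot F=0\}.
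\]
With $\mathcal R$ the Radon transform over the planes $x\cdot\omega=s$, put
\[
\mathcal T(E,B)(s,\omega)=(8\pi^2)^{-1/2}\,\partial_s\big(P_\omega\mathcal RE-\omega\times\mathcal RB\big)(s,\omega).
\]
This is the Lax--Phillips translation representation~\cite{LP}. It annihilates gradients and, by Plancherel's theorem, maps the divergence-free pairs in $L^2$ unitarily onto $H$.

For $z=(t,a)\in\R\times\R^3$ and $v,\eta\in\R^3$ define
\begin{equation}\label{eq:defs}
\begin{gathered}
\ell_z(\omega)=t-\omega\cdot a,\qquad \kappa(s)=2^{-1/2}s\,\rho(s,0,0),\\
N(v,\omega)\eta=P_\omega\eta-\omega\times(\eta\times v)=(1-\omega\cdot v)P_\omega\eta+(\omega\cdot\eta)P_\omega v,\\
\big(k_z(v)\eta\big)(\theta,\omega)=\kappa\big(\theta-\ell_z(\omega)\big)\,N(v,\omega)\eta .
\end{gathered}
\end{equation}
Let $F_t(\theta,\omega)=\mathcal T(E(t),B(t))(t-\theta,\omega)$ and $z_t=(t,q_t)$. Then~\eqref{eq:ML} becomes
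\begin{equation}\label{eq:sys}
\dot q=v=\nabla K(p),\qquad \dot p=f+k_{z_t}(v)^*F,\qquad \dot F=-k_{z_t}(v)v .
\end{equation}
Indeed, $r=\mathcal R\rho$ satisfies $r'(s)=-2\pi s\rho(s,0,0)$, and Maxwell's equations give
\[
(\partial_t+\partial_s)\mathcal T(E,B)=-(8\pi^2)^{-1/2}r'(s-\omega\cdot q)P_\omega v .
\]
Since $N(v,\omega)v=P_\omega v$, this is the third equation. The longitudinal part of $E$ is the Coulomb field of the charge and exerts no net force. The component of the Lorentz force along $\eta$ is thus the $L^2$ product of the transverse field with $\rho(\cdot-q)(\eta,\eta\times v)$. Applying $\mathcal T$ gives the second equation.

The function $\kappa$ is smooth and odd, and the convex hull of its support is $[-R,R]$. Titchmarsh's theorem~\cite{Titchmarsh} states that, for compactly supported integrable functions, the convex hulls of the supports add under convolution. Hence, for $\zeta\in L^1(c,d)$ extended by zero,
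\begin{equation}\label{eq:titch}
\kappa*\zeta=0\ \text{ on }(-\infty,d-R)\ \text{ or on }(c+R,\infty)\quad\Longrightarrow\quad\zeta=0 .
\end{equation}

\subsection{Functional spaces and thermal data}
Let $V=\{\varphi\in H:(1+\theta^2)^{1/2}\varphi\in H^2(\R\times S^2)\}$ and let $X$ be its dual, so that $V\subset H\subset X$. By the Sobolev embedding, any orthonormal basis $(\varphi_j)$ of $V$ satisfies $\sum_j|\varphi_j(\theta,\omega)|^2\le C(1+\theta^2)^{-1}$. Both inclusions are therefore Hilbert--Schmidt.

Fix an inverse temperature $\beta>0$. Let $W$ be the white noise over $H$ with covariance $\beta^{-1}I$. Its law $\gamma$ is a Gaussian measure on $X$ with full support, and
\begin{equation}\label{eq:noise}
\bE\|\psi W\|_X^2\le C\int\psi^2(1+\theta^2)^{-1}\,\d\theta\,\d\omega
\end{equation}
for bounded measurable $\psi$. This is the classical thermal state, with formal density $\exp(-\frac\beta2\int|E|^2+|B|^2)$ on transverse fields. Since $\mathcal T$ maps test fields into $V$, solutions of~\eqref{eq:sys} with $F\in X$ give distributional solutions of~\eqref{eq:ML}.

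\begin{lemma}\label{lem:wp}
System~\eqref{eq:sys} has a unique global solution for all data $(q_0,p_0,F_0)\in\R^3\times\cM\times X$. With $J_t=F_t-F_0$, the triple $(q_t,p_t,J_t)\in\R^3\times\cM\times V$ depends smoothly on $t$, $f$ and the data. Moreover $\|J_t\|_H\le C|t|$, where $C$ depends only on $\rho$.
\end{lemma}
\begin{proof}
The map $(z,v)\mapsto k_z(v)\in\mathcal L(\R^3,V)$ is smooth. Thus $(q,p,J)$ solves a smooth ordinary differential equation, Lipschitz on bounded sets, with parameters $f$ and $F_0$. Since $|v|<1$, we obtain successively bounds for $q$, $J$ and $p$ on bounded time intervals. Finally $\|k_z(v)v\|_H\le C$.
\end{proof}

The shifts $(\tau_zF)(\theta,\omega)=F(\theta+\ell_z(\omega),\omega)$ form a strongly continuous group on $V$, $H$ and $X$. They are unitary on $H$ and preserve $\gamma$. From now on we take $q_0=0$ and write $\ell_t=\ell_{z_t}$. The field seen from the particle is $G_t=\tau_{z_t}F_t$, and
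\[
S^t(p_0,F_0)=(p_t,G_t)
\]
is a continuous flow on $\cM\times X$. The Gibbs state is the probability measure
\[
\mu=\mathrm{const}\cdot e^{-\beta K(p)}\,\d p\otimes\gamma .
\]

\begin{lemma}\label{lem:gibbs}
For every bounded measurable $\Phi$ and all $t$ and $f$,
\begin{equation}\label{eq:gibbs}
\int(\Phi\circ S^t)\,e^{-\beta f\cdot q_t}\,\d\mu=\int\Phi\,\d\mu .
\end{equation}
In particular, $\mu$ is invariant when $f=0$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:gibbs}.
\end{proof}

For $f=0$, Birkhoff's theorem applied to the positive function $1-|v|$ gives
\begin{equation}\label{eq:escape}
|t|-|q_t|\to\infty\quad\text{as }|t|\to\infty,\qquad\mu\text{-almost surely.}
\end{equation}

\section{Domain-of-dependence states and return to equilibrium}\label{sec:K}

At time $t$ the charge interacts only with the window $|\theta-\ell_t(\omega)|\le R$. This window moves upward in $\theta$, because $\partial_t\ell_t=1-\omega\cdot v>0$. Radiation above the window has not yet arrived, and radiation below it has left for good. The next definition records this splitting. We then state the main result of the section, whose proof follows six lemmas.

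\begin{defi}[DoD states]\label{def:states}
Let $H_-=\one_{\{\theta<R\}}H$ and $H_+=\one_{\{\theta>R\}}H$, and let $X_\pm$ be their closures in $X$. A \emph{state} is an element $y=(p,g)$ of $\cY=\cM\times X_-$. An \emph{illumination} is an element of $X_+$. The thermal illumination is $\xi=\one_{\{\theta>R\}}W$, with law $\gamma_+$. We write $\bP_y$ for the law of the initial data $(p,g+\xi)$, and $\bE_y$ for its expectation. Finally, we put
\[
Z_t=\big(p_t,\ G_t|_{\{\theta>-R\}}\big),
\]
with values in the corresponding quotient of $\cM\times X$, and we let $\pi$ be the law of $Z_0$ under $\mu$.
\end{defi}

We have $\mu=\int\bP_y\,\mu_-(\d y)$, where $\mu_-$ is the law of $(p,\one_{\{\theta<R\}}W)$ under $\mu$. The measures $\mu_-$ and $\gamma_+$ have full support in $\cY$ and $X_+$.

\begin{theorem}\label{thm:K}
Let $K$ be relativistic or a band, and let $f=0$. Then $(S^t,\mu)$ is a Kolmogorov flow. That is, the $\sigma$-algebras $\cA_t=\sigma(Z_t)$, $t\in\R$, decrease with $t$, generate the Borel sets modulo null sets, and have trivial intersection.

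In particular, the flow is mixing and $q_t/t\to0$ almost surely. For every initial law $\nu\ll\mu$, the law of $Z_t$ converges to $\pi$ in total variation as $t\to\infty$.
\end{theorem}

\begin{lemma}[Domain of dependence]\label{lem:dod}
Let $t\ge0$ and $D_t=\{-R<\theta<\ell_t(\omega)+R\}$. Then $J_t$ is supported in $\overline{D_t}$. Adding to $F_0$ an element of $X$ that vanishes on $D_t$ does not change $(q,p,J)$ on $[0,t]$. Consequently $Z_t$ is a continuous function of $Z_0$.
\end{lemma}
\begin{proof}
For $0\le s\le t$ the function $k_{z_s}(v)\eta$ is smooth and supported in $\overline{D_t}$. It vanishes to infinite order on $\partial D_t$, so it is a limit in $V$ of functions compactly supported in $D_t$. The added element annihilates it, and the uniqueness in Lemma~\ref{lem:wp} applies. The last claim follows because $\ell_t\ge0$.
\end{proof}

Put $\xi[z]=\one_{\{\theta<\ell_z+R\}}\xi$. By~\eqref{eq:noise}, $\bE\|\xi[z]-\xi[z']\|_X^2\le C|z-z'|$. By Kolmogorov's criterion this Gaussian field has a version continuous in $z$, which we use. Under $\bP_y$ and for $t\ge0$ we split $G_t=g_t+\xi_t$, where
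\begin{equation}\label{eq:split}
g_t=\tau_{z_t}\big(g+\xi[z_t]+J_t\big)\in X_-,\qquad \xi_t=\tau_{z_t}\big(\xi-\xi[z_t]\big)\in X_+ .
\end{equation}
Let $Y_t=(p_t,g_t)$ and $\cF_t=\sigma(q_s,Y_s:0\le s\le t)$.

\begin{lemma}[Markov property]\label{lem:markov}
For all $f$, $y$ and $t\ge0$, the conditional law of $(p_t,G_t)$ given $\cF_t$ under $\bP_y$ is $\bP_{Y_t}$. There is a measurable map $\Gamma$, independent of $f$, $y$ and $t$, such that $\xi_t=\Gamma(Z_t)$ almost surely. In particular, for $f=0$ the process $Y$ is stationary under $\mu$, with marginal $\mu_-$.
\end{lemma}
\begin{proof}
We must show that $\xi_t$ is independent of $\cF_t$ and has law $\gamma_+$. Partition $\R^3$ into cubes $I$ of diameter $\delta$ with centres $a_I$, and put $z_I=(t+\delta,a_I)$. On the event $\{q_t\in I\}$ we have $\ell_t<\ell_{z_I}$. By Lemma~\ref{lem:dod}, the solutions with initial fields $g+\xi$ and $g+\xi[z_I]$ have the same $(q,p,J)$ on $[0,t]$ as soon as either satisfies $q_t\in I$.

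Thus, for $A\in\cF_t$, the event $A\cap\{q_t\in I\}$ is determined by the noise on $\{\theta<\ell_{z_I}+R\}$. It is independent of $\tau_{z_I}(\xi-\xi[z_I])$, which has law $\gamma_+$ if the event is nonempty. Test against a bounded continuous function, sum over $I$, and let $\delta\to0$. Continuity in $z$ proves the first claim.

Next take smooth functions $0\le\psi_n(\theta)\le1$ that vanish near $(-\infty,R]$ and equal one for $\theta\ge R+2^{-n}$. Then $\psi_nG_t=\psi_n\xi_t$ is a function of $Z_t$, and it converges almost surely to $\xi_t$ by~\eqref{eq:noise}. This limit defines $\Gamma$. Hence $Y_t$ is a fixed measurable function of $(p_t,G_t)$, and stationarity follows from Lemma~\ref{lem:gibbs}.
\end{proof}

We now turn to the effect of a change of illumination. Along any solution, the linearization of~\eqref{eq:sys} in $\R^6\times H$ has the form
\[
\delta\dot q=K''\delta p,\qquad \delta\dot p=k^*\delta F+A_1\delta q+A_2\delta p,\qquad \delta\dot F=A_3\delta q+A_4\delta p .
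\]
Here $k=k_{z_t}(v_t)$ and $K''=K''(p_t)$. The coefficients $A_i$ are continuous, and depend on $F_t$ only through its restriction to the window. The adjoint system is
\begin{equation}\label{eq:adj}
\dot a=-A_1^*\eta-A_3^*\Xi,\qquad \dot\eta=-K''a-A_2^*\eta-A_4^*\Xi,\qquad \dot\Xi=-k\eta ,
\end{equation}
and the pairing $a\cdot\delta q+\eta\cdot\delta p+\langle\Xi,\delta F\rangle$ is constant in time. Integrating the last equation and changing variables from $s$ to $\ell_s(\omega)$ gives, for $t'<t$,
\begin{equation}\label{eq:zeta}
(\Xi_{t'}-\Xi_t)(\cdot,\omega)=\kappa*\zeta_\omega,\qquad
\zeta_\omega(\ell_s(\omega))=\frac{N(v_s,\omega)\eta_s}{1-\omega\cdot v_s}\quad(t'\le s\le t),
\end{equation}
where $\zeta_\omega=0$ outside $[\ell_{t'}(\omega),\ell_t(\omega)]$. The convolution is jointly continuous in $(\theta,\omega)$.

\begin{lemma}[Incompatible Doppler factors]\label{lem:doppler}
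Let $|v|,|v'|<1$ and $\eta,\eta'\in\R^3$.
\begin{enumerate}
\item If $N(v,\omega)\eta=0$ for all $\omega\in S^2$, then $\eta=0$.
\item If $v'\notin\{0,v\}$ and
\[
\frac{N(v,\omega)\eta}{1-\omega\cdot v}=\frac{N(v',\omega)\eta'}{1-\omega\cdot v'}\qquad\text{for all }\omega\in S^2,
\]
then $\eta=\eta'=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take $\omega\perp\eta$. For (2), clear the denominators. The resulting polynomial identity holds on the complex quadric $\omega\cdot\omega=1$. Evaluate it at
\[
\omega=|v'|^{-2}v'+i\,(|v'|^{-2}-1)^{1/2}(e_1\cos\varphi+e_2\sin\varphi),
\]
where $e_1,e_2$ are orthonormal and orthogonal to $v'$. At these points $\omega\cdot v'=1$, and the identity reads
\[
\big(\omega\cdot(v'-v)\big)\,(\omega\cdot\eta')\,(v'-\omega)=0 .
\]
The last factor never vanishes, and the first is a nonzero trigonometric polynomial in $\varphi$. Hence $\omega\cdot\eta'=0$ for all $\varphi$, so $\eta'=0$. Now apply (1).
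\end{proof}

Given a solution and $t_0\ge0$, put $H(t_0)=\one_{\{\theta>\ell_{t_0}+R\}}H$. Adding $h\in H(t_0)$ to $F_0$ changes neither the trajectory nor the system~\eqref{eq:adj} on $[0,t_0]$. Below, $(\delta q,\delta p,\delta F)$ denotes the linearized solution with initial value $(0,0,h)$.

\begin{lemma}[Steering the particle]\label{lem:steer}
For $t>t_0$ the map $h\mapsto\delta p_t$ takes $H(t_0)$ onto $\R^3$. If $K''(p_t)$ is invertible, then $h\mapsto(\delta q_t,\delta p_t)$ takes $H(t_0)$ onto $\R^6$.
\end{lemma}
\begin{proof}
Suppose $a_t\cdot\delta q_t+\eta_t\cdot\delta p_t=0$ for all $h\in H(t_0)$, and solve~\eqref{eq:adj} backward from $(a_t,\eta_t,0)$. The linearized solution equals $(0,0,h)$ at time $t_0$. Hence $\Xi_{t_0}=0$ for $\theta>\ell_{t_0}+R$. By~\eqref{eq:zeta} and~\eqref{eq:titch}, $\zeta_\omega=0$ for every $\omega$. Lemma~\ref{lem:doppler}(1) gives $\eta=0$ on $[t_0,t]$. Then $\Xi=0$ there, and the second equation in~\eqref{eq:adj} gives $K''(p_t)a_t=0$. Both claims follow.
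\end{proof}

For the rest of this section the reference solutions have $f=0$. Given a state $y$, call a pair $(t,\xi)\in(0,\infty)\times X_+$ \emph{admissible} if $t-|q_t|>2R$. This means that
\[
\cO_t=\{\theta>\ell_t(\omega)-R\}
\]
lies strictly above the initial window. Let $\cY_0$ be the open set of states that have an admissible pair. The next lemma is the central step: a suitable illumination makes the whole window controllable, and not only the particle.

\begin{lemma}[Steering the window]\label{lem:onto}
Every $y\in\cY_0$ has an admissible pair $(t_0,\xi_0)$ for which the operator
\[
L:H_+\to\R^6\times\one_{\cO_{t_0}}H,\qquad Lh=\big(\delta q_{t_0},\delta p_{t_0},\one_{\cO_{t_0}}\delta F_{t_0}\big),
\]
is onto.
\end{lemma}
\begin{proof}
\emph{Step 1: the obstruction is finite-dimensional.} For any admissible $(t,\xi)$, the corresponding operator $L$ is the sum of $h\mapsto(0,0,\one_{\cO_t}h)$ and a compact operator, because $\delta F_t-h$ depends boundedly on $h$ with values in $V$. Its range is therefore closed and of finite codimension.

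By the constancy of the pairing, the orthogonal complement of the range corresponds to the solutions of~\eqref{eq:adj} such that
\begin{equation}\label{eq:trapped}
\Xi_0=0\ \text{ for }\theta>R,\qquad \Xi_t=0\ \text{ for }\theta<\ell_t-R .
\end{equation}
Let $\cN(t,\xi)$ be the space of their initial values $(a_0,\eta_0,\Xi_0)$. By~\eqref{eq:zeta}, the second condition at time $t$ implies the same condition at all earlier times. So $\cN(t,\xi)$ decreases with $t$.

Choose an admissible $(t_0,\xi_0)$ that minimizes $\dim\cN$. For $t>t_0$ and $h\in H(t_0)$ the pair $(t,\xi_0+h)$ is admissible, and
\[
\cN(t,\xi_0+h)\subset\cN(t_0,\xi_0+h)=\cN(t_0,\xi_0).
\]
Minimality forces equality. Fix an element of $\cN(t_0,\xi_0)$, and let $(a^h,\eta^h,\Xi^h)$ be the adjoint solution with this initial value along the solution illuminated by $\xi_0+h$. It satisfies~\eqref{eq:trapped} for \emph{every} $h\in H(t_0)$ and \emph{every} $t>t_0$. We must show that it vanishes.

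\emph{Step 2: the bootstrap.} Fix $t>t_0$, and suppose $h,h'\in H(t_0)$ give the same position $q_t$, hence the same $\ell_t$. Apply~\eqref{eq:zeta} with $t'=0$ to both adjoint solutions. They share $\Xi_0$, so~\eqref{eq:trapped} gives
\[
\kappa*(\zeta^h_\omega-\zeta^{h'}_\omega)=0\quad\text{on }(-\infty,\ell_t(\omega)-R).
\]
By~\eqref{eq:titch}, $\zeta^h_\omega=\zeta^{h'}_\omega$ on $[0,\ell_t(\omega)]$. At the right endpoint this reads
\begin{equation}\label{eq:same}
\frac{N(v^h_t,\omega)\eta^h_t}{1-\omega\cdot v^h_t}=\frac{N(v^{h'}_t,\omega)\eta^{h'}_t}{1-\omega\cdot v^{h'}_t}\qquad(\omega\in S^2).
\end{equation}

Suppose $K''(p^h_t)$ is invertible. By Lemma~\ref{lem:steer}, $h'\mapsto(q^{h'}_t,v^{h'}_t)$ is a submersion at $h$. We may therefore choose $h'$ with $q^{h'}_t=q^h_t$ and $v^{h'}_t\notin\{0,v^h_t\}$. Then~\eqref{eq:same} and Lemma~\ref{lem:doppler}(2) give $\eta^h_t=0$. The map $h\mapsto p^h_t$ is open by Lemma~\ref{lem:steer}, so the set of $h$ with $K''(p^h_t)$ invertible is dense. By continuity, $\eta^h_t=0$ for all $h\in H(t_0)$ and all $t>t_0$.

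\emph{Step 3: conclusion.} Fix $t_1>t_0$ and $h$ with $K''(p^h_{t_1})$ invertible. By Step~2, $\Xi^h_t$ is constant for $t>t_0$, and it vanishes for $\theta<\ell_t-R$. For $\omega\ne\omega'$ we have
\[
\ell_t(\omega)+\ell_t(\omega')\ge(2-|\omega+\omega'|)\,t\to\infty .
\]
Thus $\ell_t(\omega)\to\infty$ for all but at most one $\omega$, and $\Xi^h_t=0$ in $H$ for $t>t_0$. The second equation in~\eqref{eq:adj} now gives $a^h_{t_1}=0$. The adjoint solution vanishes at $t_1$, and hence identically.
\end{proof}

\begin{lemma}[Local minorization]\label{lem:minor}
For each $y_0\in\cY_0$ there are $t_1>0$, a nonzero finite measure $Q$ and a constant $C$ such that
\begin{equation}\label{eq:minor}
\bP_y(Z_{t_1}\in A)\ge Q(A)-C\delta,\qquad \delta:=|f|+\operatorname{dist}(y,y_0),
\end{equation}
for all Borel sets $A$, whenever $\delta$ is sufficiently small. Here $Z_{t_1}$ is computed with the external force $f$. Moreover $Q\ll\pi$.
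\end{lemma}
\begin{proof}
Take $(t_0,\xi_0)$ from Lemma~\ref{lem:onto}, and fix the set $\cO=\cO_{t_0}$ of that solution. By Lemma~\ref{lem:wp} the map
\[
\Theta_t(f,y,\xi)=(q_t,p_t,\one_\cO J_t)
\]
is smooth; we use local coordinates on $\cM$. The operator
\[
h\mapsto D_\xi\Theta_t(0,y_0,\xi_0)h+(0,0,\one_\cO h)
\]
is onto at $t=t_0$ and norm-continuous in $t$. It therefore has a bounded right inverse $\Lambda$ at some time $t_1>t_0$.

Apply the implicit function theorem, with $h=\Lambda w$, to the equation
\begin{equation}\label{eq:match}
\Theta_{t_1}(f,y,\xi+h)+(0,0,\one_\cO h)=\Theta_{t_1}(0,y_0,\xi).
\end{equation}
We obtain a smooth solution $h(f,y,\xi)\in H_+$ near $(0,y_0,\xi_0)$, with $h(0,y_0,\xi)=0$. On a small ball about $\xi_0$ in $X_+$ it satisfies
\[
\|h\|_H+\|D_\xi h\|_{X_+\to H}\le C\delta .
\]

Equation~\eqref{eq:match} says that the solutions determined by $(f,y,\xi+h)$ and $(0,y_0,\xi)$ have the same position and momentum at time $t_1$, and the same field on $\cO$. Since $t_1>t_0$, we have $\{\theta>\ell_{t_1}-R\}\subset\cO$ if the ball is small. The two solutions thus have the same $Z_{t_1}$.

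Multiply $h$ by a fixed smooth cutoff supported in that ball and equal to one on a smaller ball $B$, and call the result $\tilde h$. Define
\[
Q(A)=\gamma_+\{\xi\in B:\ Z_{t_1}(0,y_0,\xi)\in A\}.
\]
Its mass is $\gamma_+(B)>0$. Lemma~\ref{lem:shift} gives
\[
\bP_y(Z_{t_1}\in A)\ge\gamma_+\{\xi:Z_{t_1}(f,y,\xi+\tilde h)\in A\}-C\delta\ge Q(A)-C\delta .
\]

Finally, let $\pi(A)=0$ and $f=0$. By invariance, $\bP_y(Z_{t_1}\in A)=0$ for $\mu_-$-almost every $y$. Such $y$ accumulate at $y_0$, so $Q(A)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K}]
By Lemma~\ref{lem:dod} the $\cA_t$ decrease. For $t<0$, $Z_t$ determines the trajectory on $[t,0]$. It hence determines $p_0$ and the restriction of $F_0=\tau_{-z_t}G_t-J_t$ to $\{\theta>\ell_t-R\}$. By~\eqref{eq:escape}, the $\cA_t$ generate the Borel sets modulo null sets.

The open set $\cY_0$ has full $\mu_-$-measure, again by~\eqref{eq:escape}. For a band it is all of $\cY$. In the relativistic case it contains $\cM\times H_-$: for such states and $\xi=0$, conservation of $K(p)+\frac12\|F\|_H^2$ bounds the speed away from one. Since $\cM\times H_-$ is dense and connected, $\cY_0$ is connected in both cases.

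Let $A\in\bigcap_t\cA_t$. Then $S^nA\in\bigcap_t\cA_t$ as well. Put $\phi_n(y)=\bP_y(S^nA)$. By Lemma~\ref{lem:markov}, $\phi_n(Y_n)=\mu(A\mid\cF_n)$. The algebra $\cF_n$ determines $Y_0$ and $\xi[z_n]$, so by~\eqref{eq:escape} these algebras also generate everything modulo null sets. The martingale convergence theorem gives $\phi_n(Y_n)\to\one_A$. By stationarity,
\begin{equation}\label{eq:01}
\int\min(\phi_n,1-\phi_n)\,\d\mu_-\to0,\qquad\int\phi_n\,\d\mu_-=\mu(A).
\end{equation}

Let $y_0\in\cY_0$, and let $\alpha>0$ be the mass of the measure $Q$ in Lemma~\ref{lem:minor}. Both $S^nA$ and its complement belong to $\cA_{t_1}$. Applying~\eqref{eq:minor} to both, we find an open neighbourhood $U$ of $y_0$ on which every $\phi_n$ has oscillation at most $1-\alpha/2$. For each $n$, then, either $\sup_U\phi_n\le1-\alpha/4$ or $\inf_U\phi_n\ge\alpha/4$.

Cover $\cY_0$ by countably many such sets $U\subset\cY_0$. By~\eqref{eq:01} and a diagonal argument, along a subsequence $\phi_n$ converges in measure on each $U$ to the constant $0$ or the constant $1$. Since $\mu_-$ has full support, overlapping sets give the same constant. By connectedness all the constants agree, and so $\mu(A)\in\{0,1\}$.

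For $\nu=b\mu$, the reverse martingale theorem gives $\bE_\mu(b\mid\cA_t)\to1$ in $L^1$, which is the asserted convergence in total variation. Mixing follows because the $\cA_t$ generate. Finally $\int v\,\d\mu=0$, so $q_t/t\to0$ by the ergodic theorem.
\end{proof}

\section{Exponential mixing, Brownian motion and Ohm's law}\label{sec:exp}

Throughout this section $K$ is a band. The window then moves through its own width within the time $2R/(1-c_*)$, whatever the state. This is the analogue of the traversal time in~\cite{AB}, and it makes the convergence in Theorem~\ref{thm:K} uniform. We state the main theorem and derive its two corollaries first. Its proof closes the section.

\begin{theorem}\label{thm:exp}
There are constants $f_0,C,c>0$ with the following property. For each $|f|\le f_0$ there is a probability measure $\pi_f$, with $\pi_0=\pi$, such that
\begin{equation}\label{eq:exp}
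|\bP_y(Z_t\in A)-\pi_f(A)|\le Ce^{-ct}
\end{equation}
for all $y\in\cY$, all $t\ge0$ and all Borel sets $A$.
\end{theorem}

Let $j(f)=\int\nabla K(p)\,\d\pi_f$ be the steady velocity, so that $j(0)=0$. Since $\bE_\mu v_0=0$, the theorem gives, uniformly for $|f|\le f_0$,
\begin{equation}\label{eq:corr}
|\bE_yv_t-j(f)|\le Ce^{-ct},\qquad|\bE_\mu(v_t\otimes v_0)|\le Ce^{-ct}.
\end{equation}
We define the Green--Kubo matrix, with the dynamics at $f=0$, by
\[
D=\int_0^\infty\bE_\mu(v_t\otimes v_0)\,\d t .
\]

\begin{corr}[Brownian motion]\label{cor:bm}
Let $f=0$. The matrix $D+D^T$ is positive definite. Under $\mu$, and under every $\bP_y$, the process $(\varepsilon q_{t/\varepsilon^2})_{t\ge0}$ converges in law in $C([0,\infty);\R^3)$, as $\varepsilon\to0$, to a Brownian motion with covariance $D+D^T$.
\end{corr}
\begin{proof}
For $|f|\le f_0$, the function $u(y)=\int_0^\infty(\bE_yv_t-j(f))\,\d t$ is bounded. By Lemma~\ref{lem:markov},
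\begin{equation}\label{eq:mart}
M_t=q_t-tj(f)+u(Y_t)-u(Y_0)
\end{equation}
is an $\cF_t$-martingale, and its unit increments are bounded.

For $f=0$ these increments are stationary and ergodic under $\mu$, by Lemma~\ref{lem:markov} and Theorem~\ref{thm:K}. The quadratic variation of $\varepsilon M_{\lfloor t/\varepsilon^2\rfloor}$ therefore converges almost surely to $t\Sigma$, where
\[
\Sigma=\bE_\mu(M_1\otimes M_1)=\lim_{n\to\infty}n^{-1}\bE_\mu(q_n\otimes q_n)=D+D^T .
\]
Martingales with this property whose jumps tend uniformly to zero converge to a Brownian motion with covariance $\Sigma$~\cite[Ch.~7, Thm.~1.4]{EK}. Since $q_t-M_{\lfloor t\rfloor}$ is bounded, this proves convergence under $\mu$.

The process $(q_{s+t}-q_s)_{t\ge0}$ is a function of $Z_s$ and differs from $(q_t)$ by at most $2s$. Its law under $\bP_y$ is within $Ce^{-cs}$ of the law of $q$ under $\mu$. Letting $\varepsilon\to0$ and then $s\to\infty$ gives convergence under $\bP_y$.

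Suppose $e\cdot\Sigma e=0$ for a unit vector $e$. Then $|e\cdot q_n|\le2\sup|u|$ for all $n$, $\mu$-almost surely. By continuity and full support, this holds for all initial data. But for each $p$, with $v=\nabla K(p)$, system~\eqref{eq:sys} has the solution
\[
p_t=p,\qquad q_t=tv,\qquad F_t(\theta,\omega)=\frac{N(v,\omega)v}{1-\omega\cdot v}\int_{-\infty}^{\theta-\ell_t(\omega)}\kappa(s)\,\d s .
\]
The force vanishes because $\kappa$ is odd and its primitive is even. Hence $e\cdot\nabla K\equiv0$, contrary to Definition~\ref{def:K}.
\end{proof}

\begin{corr}[Ohm's law and the Einstein relation]\label{cor:ohm}
For $|f|\le f_0$ we have $q_t/t\to j(f)$ almost surely, under $\mu$ and under every $\bP_y$. As $f\to0$,
\[
j(f)=\beta Df+o(|f|).
\]
\end{corr}
\begin{proof}
The first claim is the strong law for the martingale~\eqref{eq:mart}. Next, \eqref{eq:gibbs} at time $s$, with $\Phi=v_t$, reads $\bE_\mu(v_{t+s}e^{-\beta f\cdot q_s})=\bE_\mu v_t$. Hence
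\[
\bE_\mu v_{t+s}-\bE_\mu v_t=\bE_\mu\big(v_{t+s}(1-e^{-\beta f\cdot q_s})\big).
\]
Divide by $s$, let $s\to0$, and integrate in $t$. This gives
\[
j(f)=\beta\Big(\int_0^\infty\bE_\mu(v_t\otimes v_0)\,\d t\Big)f ,
\]
where $v_t$ is computed with the force $f$. By Lemma~\ref{lem:wp}, \eqref{eq:corr} and dominated convergence, the integral tends to $D$ as $f\to0$.
\end{proof}

\begin{rem}\label{rem:scalar}
Both theorems and both corollaries also hold for the scalar wave field,
\[
\partial_t^2\phi-\Delta\phi=-\rho(x-q),\qquad\dot p=f-\int\rho(x-q)\nabla\phi\,\d x .
\]
Let $\phi_q$ be the decaying solution of $\Delta\phi_q=\rho(\cdot-q)$, and replace $\mathcal T$ by
\[
(8\pi^2)^{-1/2}\partial_s\big(\mathcal R\partial_t\phi-\partial_s\mathcal R(\phi-\phi_q)\big).
\]
This yields~\eqref{eq:sys} with scalar $F$ and $N(v,\omega)\eta=\omega\cdot\eta$. The form of $N$ is used only in Lemma~\ref{lem:doppler} and Appendix~\ref{app:gibbs}. Part (1) of that lemma is now immediate, and the proof of part (2) applies without the factor $v'-\omega$. In the appendix the force no longer depends on $p$.
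\end{rem}

\begin{rem}\label{rem:limits}
The constants in Theorem~\ref{thm:exp} come from compactness and are not explicit. In the relativistic case the momentum space is not compact, and Lemma~\ref{lem:tight} below fails. An invariance principle would then require, in addition, a bound on the duration of excursions to large momenta. We have not proved such a bound.
\end{rem}

Fix a smooth function $\chi(\theta)$ equal to one for $\theta\ge-R$ and to zero for $\theta\le-2R$. For $y=(p,g)$ put $\chi y=(p,\chi g)$. By Lemma~\ref{lem:dod}, $(Z_t)_{t\ge0}$ has the same law under $\bP_y$ and $\bP_{\chi y}$.

\begin{lemma}[Renewal of the window]\label{lem:tight}
Let $T=3R/(1-c_*)$. There is a compact set $\mathcal C\subset\cY$ such that $\bP_y(\chi Y_T\in\mathcal C)\ge1/2$ for all $y$ and $f$.
\end{lemma}
\begin{proof}
Consider the three terms of $g_T$ in~\eqref{eq:split}. Since $\ell_T\ge3R$, we have $\chi\tau_{z_T}g=0$. The term $\chi\tau_{z_T}J_T$ lies in a fixed ball of $H$, which is relatively compact in $X$. Finally, $a\mapsto\chi\tau_{(T,a)}\xi[(T,a)]$ is a random continuous function on $\{|a|\le T\}$ that does not depend on $y$ or $f$. With probability at least $1/2$ it belongs to a fixed compact set of functions, and the values of these functions form a compact subset of $X_-$. The space $\cM$ is compact.
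\end{proof}

\begin{lemma}\label{lem:spread}
Let $Q\ll\pi$ have mass $\alpha>0$. For every sufficiently large $s$ there is $f_s>0$ such that
\[
Q(Z_s\in A)\ge\alpha\big(\pi(A)-\tfrac18\big)
\]
for all $|f|\le f_s$ and all Borel sets $A$. Here $Z_s$ is regarded as a function of $Z_0$.
\end{lemma}
\begin{proof}
The measure $Q$ is the law of $Z_0$ under $b\mu$ for some $b\in L^1(\mu)$. For $f=0$ and $s$ large, Theorem~\ref{thm:K} gives the inequality with $1/16$ in place of $1/8$.

By~\eqref{eq:gibbs}, the image of $b\mu$ under $S^s$ has density $(be^{\beta f\cdot q_s})\circ S^{-s}$ with respect to $\mu$. This defines an isometry of $L^1(\mu)$. For bounded continuous $b$ the density depends continuously on $f$ in $L^1(\mu)$, by dominated convergence. By approximation the same holds for every $b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Since $\cY_0=\cY$, Lemma~\ref{lem:minor} lets us cover $\mathcal C$ by finitely many open sets $U_i$, with times $t_i$ and measures $Q_i\ll\pi$ of masses $\alpha_i>0$, such that
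\[
\bP_y(Z_{t_i}\in A)\ge Q_i(A)-\alpha_i/8
\]
for $y\in U_i$ and all small $f$. Choose $t'$ so large that Lemma~\ref{lem:spread} applies to each $Q_i$ with $s=t'-t_i$. Then choose $f_0>0$ so that all these inequalities hold for $|f|\le f_0$. We obtain
\[
\bP_y(Z_{t'}\in A)\ge\alpha_i\big(\pi(A)-\tfrac14\big)\qquad(y\in U_i).
\]

Put $\alpha=\min_i\alpha_i$ and $t_*=T+t'$. By Lemmas~\ref{lem:markov} and~\ref{lem:tight}, $\bP_y(Z_{t_*}\in A)\ge\alpha/8$ for every $y\in\cY$ whenever $\pi(A)\ge1/2$. Every Borel set or its complement has this property. Hence the function
\[
\Delta(t)=\sup_{y,y',A}|\bP_y(Z_t\in A)-\bP_{y'}(Z_t\in A)|
\]
satisfies $\Delta(t_*)\le1-\alpha/8$.

We claim that $\Delta(t+s)\le\Delta(t)\Delta(s)$. Let $\phi(y)=\bP_y(Z_s\in A)$, so that
\begin{equation}\label{eq:mixture}
\bP_y(Z_{t+s}\in A)=\bE_y\phi(Y_t).
\end{equation}
The function $\phi$ has oscillation at most $\Delta(s)$, and it depends only on $p$ and $g|_{\{\theta>-R\}}$. By Lemma~\ref{lem:markov}, $g_t=G_t-\Gamma(Z_t)$ almost surely. Thus $\phi(Y_t)$ agrees almost surely with a measurable function of $Z_t$ that does not depend on $y$. We may take its values in $[\inf\phi,\sup\phi]$, and the claim follows.

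Consequently $\Delta(t)\le Ce^{-ct}$, uniformly for $|f|\le f_0$. By~\eqref{eq:mixture}, the law of $Z_{t+s}$ under $\bP_y$ is a mixture of laws of $Z_s$. It is therefore within $\Delta(s)$ of the law of $Z_s$ under any $\bP_{y'}$. So these laws converge in total variation to a limit $\pi_f$ independent of $y$, and~\eqref{eq:exp} holds. For $f=0$, integrating against $\mu_-$ gives $\pi_0=\pi$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:gibbs}}\label{app:gibbs}

In this appendix $q_0$ is arbitrary. Since $V\subset H$ is compact, $H$ has an orthonormal basis that is also an orthogonal basis of $V$. Let $\Pi_n$ project onto its first $n$ elements, and replace $k$ by $\Pi_nk$ in~\eqref{eq:sys}. Then $(I-\Pi_n)F$ is constant, and $(q,p,\Pi_nF)$ solves a finite-dimensional system that conserves
\[
K(p)-f\cdot q+\tfrac12\|\Pi_nF\|_H^2 .
\]

This system is divergence-free. Indeed, $\dot q$ does not depend on $q$, and $\dot F$ does not depend on $F$. By~\eqref{eq:defs} the force has the form $E_n+\nabla K(p)\times B_n$, with $E_n$ and $B_n$ independent of $p$, and its divergence in $p$ is zero. The truncated evolution therefore preserves the measure $e^{\beta f\cdot q}\,\d q\,\d\mu(p,F)$.

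As $n\to\infty$, $\Pi_nk_z(v)\to k_z(v)$ in $\mathcal L(\R^3,V)$, locally uniformly in $(z,v)$. By Gronwall's inequality the truncated solutions converge for all data. Since $|q_t-q_0|\le|t|$, dominated convergence extends the invariance to~\eqref{eq:sys}, for test functions
\[
\psi(q)\,\Phi(p,\tau_{(t,q)}F)
\]
with $\psi\in C_c(\R^3)$ and $\Phi$ bounded and continuous.

The solution with data $(q_0,p_0,F_0)$ is the translate by $q_0$ of the solution with data $(0,p_0,\tau_{(0,q_0)}F_0)$. As the shifts preserve $\gamma$, the invariance reads
\[
\iint e^{\beta f\cdot a}\psi(a+q_t)\,(\Phi\circ S^t)\,\d a\,\d\mu=\int e^{\beta f\cdot a}\psi(a)\,\d a\int\Phi\,\d\mu ,
\]
where $q_t$ now starts at the origin. Changing variables in $a$ gives~\eqref{eq:gibbs} for bounded continuous $\Phi$, and hence for bounded measurable $\Phi$. \qed

\section{Nonlinear shifts of the thermal illumination}

The following estimate is standard; compare~\cite{Shirikyan}. We include a proof.

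\begin{lemma}\label{lem:shift}
Let $h:X_+\to H_+$ be a $C^1$ map with $\|h\|_H+\|Dh\|_{X_+\to H}\le\delta$ everywhere. If $\delta$ is sufficiently small, then
\[
|\gamma_+\{\xi:\xi+h(\xi)\in A\}-\gamma_+(A)|\le C\delta
\]
for all Borel sets $A$, where $C$ depends only on $\beta$.
\end{lemma}
\begin{proof}
For $0\le s\le1$ the map $T_s=I+sh$ is a $C^1$ diffeomorphism of $X_+$, and $h_s=h\circ T_s^{-1}$ satisfies the hypothesis with $2\delta$. Let $\Phi$ be $C^1$, bounded and with bounded derivative, and put $\Phi_s=\Phi\circ T_1\circ T_s^{-1}$. Then $\partial_s\Phi_s=-D\Phi_s\,h_s$.

Gaussian integration by parts and the $L^2$ bound for the Gaussian divergence~\cite[Prop.~1.3.1]{Nualart} give
\[
\Big|\int D\Phi_s\,h_s\,\d\gamma_+\Big|\le\sup|\Phi|\,\Big(\int\big(\beta\|h_s\|_H^2+\|Dh_s\|^2_{\mathrm{HS}(H_+)}\big)\,\d\gamma_+\Big)^{1/2}.
\]
The inclusion $H\subset X$ is Hilbert--Schmidt, so the right side is at most $C\delta\sup|\Phi|$. Integrating in $s$ bounds $|\int(\Phi\circ T_1-\Phi)\,\d\gamma_+|$ by the same quantity. Such functions $\Phi$ determine the total variation norm on a separable Hilbert space.
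\end{proof}

\end{document}
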